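\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{remark}{{\em Remark}}
\newtheorem{Corollary}{Corollary}
\newtheorem{Question}{{\em Question}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tC}{\widetilde{\mathcal{C}}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Sp}{\mathrm{Sp}}

\title[Holomorphic Forms on Moduli of Curves]
{Holomorphic Forms on Moduli of Curves \\ with Level and Spin Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em 2020 Mathematics Subject Classification}: 14H10, 14C30, 11F46}

\begin{document}

\begin{abstract}
We prove that the moduli space of stable $n$-pointed curves of genus $g$
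with level $N$ structure has no nonzero holomorphic $p$-forms for $0<p<g$,
whatever $n$ and $N$ are. The range is optimal in every genus $g\ge2$ when
$8$ divides $N$. The vanishing applies in particular to moduli of spin
curves. Without level structure we obtain a statement in all degrees: for
$g\ge2$, every holomorphic form of degree $p>0$ is a sum of forms depending
on at most $p-2g+2$ marked points.
\end{abstract}

\maketitle

\section{Introduction}

The Hodge numbers of type $(p,0)$ are among the most basic birational
invariants of a variety. For moduli of abelian varieties, holomorphic forms
are Siegel modular forms, and representation theory restricts their degrees:
by a theorem of Weissauer \cite{Wei}, there are none of degree $0<p<g$, at
any level. No such theory is available for moduli of curves.

This paper deals with the space $\Mb_{g,n}$ of stable pointed curves and
with its coverings $\Mb_{g,n}[N]$ defined by level $N$ structures. The
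latter dominate every component of the moduli space $\overline S_{g,n}$ of
pointed spin curves. We work over the complex numbers.

Bini and Fontanari \cite[Theorem 1]{BF} proved that $h^{p,0}(\Mb_{g,n})=0$
for $0<p<11$. The forms of degree at most $18$ on $\Mb_{g,n}$ have since
been classified: see \cite{CLP}, \cite{Fon}, \cite{CLPW}. For large $g$,
homological stability and the Madsen--Weiss theorem give vanishing up to
about $2g/3$ (cf.\ \cite{CLP}). Less is known for the coverings. The cases
$p=1$, $g\ge3$ and $p=2$, $g\ge5$ follow from results of Hain \cite{Hain1}
and Putman \cite{Put1}; see also \cite{FNPT}. Putman's stability theorem
\cite{Put2} gives vanishing for $g\ge2p^2+7p+2$. For spin curves the known
stable range is about $2g/5$ \cite{RW}.

The proof in \cite{BF} follows the method of Arbarello and Cornalba
\cite{AC}: a form of small degree is determined by its restriction to the
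boundary. By itself this reduces each degree to finitely many initial cases,
which soon become inaccessible. We add a constraint on the restrictions that
can occur. It comes from the deformations of a curve with a cusp, and it
removes the need for initial cases of genus greater than two.

In Section~\ref{level} we prove that $h^{p,0}(\Mb_{g,n}[N])=0$ for $0<p<g$,
and deduce the same for spin curves. In Section~\ref{theta} we show that
this range is optimal. In Section~\ref{one} we treat $N=1$, where we bound,
in every degree, the number of marked points on which a form can depend. In
particular $h^{p,0}(\Mb_{g,n})=0$ for $0<p<2g-2$. We do not determine the
optimal range for $\Mb_{g,n}$ itself or for spin curves; these problems are
stated at the end.

\section{$(p,0)$ Hodge Numbers of Moduli Spaces with Level Structure}
\label{level}

Let $\M_{g,n}[N]$ parametrize smooth pointed curves $C$ with a symplectic
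basis of $H_1(C,\Z/N)$, and let $\Mb_{g,n}[N]$ be the normalization of
$\Mb_{g,n}$ in it. This space has finite quotient singularities. By a
holomorphic form we mean an element of $H^{p,0}$, or equivalently a
holomorphic form on a smooth projective model. Such forms are closed. They
pull back to holomorphic forms under morphisms, and under meromorphic maps
from complex manifolds. We write $\Delta_0$ for the divisor of curves with a
non-separating node.

In genus one there are nonzero $1$-forms for $N\ge6$, so no range of
vanishing can be independent of both $g$ and $N$. The best range independent
of $N$ turns out to be the same as for abelian varieties.

\begin{Theorem}\label{main}
Let $g\ge1$, $N\ge1$ and $n\ge0$, with $n>2-2g$.
\begin{enumerate}
\item[(i)] If $0<p<g$, then $h^{p,0}(\Mb_{g,n}[N])=0$.
\item[(ii)] If $g\ge2$ and $8\mid N$, then $h^{g,0}(\Mb_{g,n}[N])\ne0$.
\end{enumerate}
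\end{Theorem}

Part (ii) is proved in Section~\ref{theta}. For part (i) we need three local
lemmas. Let $C$ be a smooth curve of genus $h\ge2$ with canonical bundle $K$,
and let $\mathcal C\to B$ be its Kuranishi family over a small ball. The
cotangent space of $B$ at $[C]$ is $W=H^0(K^2)$. Evaluation at $y\in C$, in
a local coordinate $z$ centred at $y$, is a tangent vector $S(y)$ to $B$.
This is the \emph{Schiffer variation} at $y$, represented up to a nonzero
factor by the cocycle $z^{-1}\partial_z$. The vectors $S(y)$ span the
tangent space.

Let $L$ be a line bundle of degree $0$ on $C$. We view an element
$s=\sum s_a\otimes\omega_a$ of $\bigwedge^jW\otimes H^0(K\otimes L)$ as a
section $s(z_1,\dots,z_j;y)$ of a line bundle on $C^{j+1}$, alternating in
the $z_i$. Part (b) below is a case of Green's vanishing theorem
\cite[Theorem 3.a.1]{Green}. For $j=0$, the condition in (a) is studied for
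bundles of any rank in \cite{LL}.

\begin{Lemma}\label{koszul}
The element $s$ is zero in each of the following cases:
\begin{enumerate}
\item[(a)] $j<h^0(K\otimes L^{-1})$, and $\sum s_a\wedge(\omega_a\eta)=0$
for all $\eta\in H^0(K\otimes L^{-1})$;
\item[(b)] $L$ is trivial, $j\ge h$, and $s(y,z_2,\dots,z_j;y)=0$
identically.
\end{enumerate}
\end{Lemma}

\begin{proof}
The hypothesis in (a) reads
$$
\sum_{i=0}^j(-1)^i\,s(z_0,\dots,\widehat{z_i},\dots,z_j;z_i)\,\eta(z_i)=0 .
$$
For general $z_0,\dots,z_j$, some $\eta$ vanishes at $z_1,\dots,z_j$ but not
at $z_0$. Hence $s=0$. In case (b), the $1$-form $s(z_1,\dots,z_j;\cdot)$
vanishes at $j\ge h$ general points, so it is zero.
\end{proof}

Consider a nonzero $p$-form on an $n$-fold fibre product of curves. Its
\emph{vertical degree} is the largest $r$ such that its contraction with the
vertical directions of $r$ of the factors is nonzero. These contractions,
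indexed by the subsets $A\subset\{1,\dots,n\}$ with $r$ elements, are its
\emph{leading parts}. By maximality of $r$, they are $(p-r)$-forms in the
directions of the base only.

Let $\tC\to\mathcal C$ be the family of \'etale coverings with group
$H=H_1(C,\Z/N)$, and let $\tC^n$ be its $n$-th fibre power over $B$.

\begin{Lemma}\label{higgs}
Let $\beta\ne0$ be a closed holomorphic $p$-form on $\tC^n$ of vertical
degree $r\ge1$. Then $p-r\ge h-1$. If $\beta$ descends to $\mathcal C^n$,
then $p-r\ge h$.

Moreover, a closed holomorphic form of degree $p\le h$ on $\tC^n$ which is
invariant under the diagonal action of $H$ is pulled back from $B$.
\end{Lemma}

\begin{proof}
We may assume that $H^n$ acts on $\beta$ by a character
$(\chi_1,\dots,\chi_n)$. Let $L_1,\dots,L_n$ be the corresponding torsion
line bundles. A nonzero leading part $s$ has values in
$$
\textstyle\bigwedge^{p-r}W\otimes\bigotimes_{i\in A}H^0(K\otimes L_i)
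\otimes\bigotimes_{i\notin A}H^0(L_i).
$$
In particular $\chi_i=1$ for $i\notin A$. Fix the points outside $A$ along
holomorphic sections, and integrate $\beta$ over products of locally
constant $1$-cycles in the other factors. The results are closed forms on
$B$, and they are the periods of $s$. Thus $s$ is closed for the
Gauss--Manin connection.

For $i\in A$, project this equation to $H^{0,1}$ in the $i$-th factor. The
graded part of the connection is cup product with the Kodaira--Spencer
class, which is dual to the multiplication
$$
H^0(K\otimes L_i)\otimes H^0(K\otimes L_i^{-1})\longrightarrow W.
$$
We obtain the equation of Lemma~\ref{koszul}(a) in the $i$-th factor.
Therefore $p-r\ge h^0(K\otimes L_i^{-1})$, which is $h$ if $\chi_i=1$ and
$h-1$ otherwise.

For a diagonally invariant form we have $\prod\chi_i=1$. If $r=1$, all
$\chi_i$ are then trivial, so $p\ge h+1$. If $r\ge2$, again $p\ge h+1$.
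Hence $p\le h$ forces $r=0$, and the form comes from $B$ because the fibres
are compact and connected.
\end{proof}

Now fix $y_0\in C$, and let $C_0$ be the curve of arithmetic genus $h+1$
obtained by making a cusp at $y_0$. The base of its miniversal deformation
is a smooth germ $U=U'\times D$. Here $D\subset\C^2$ is the base of the
deformation $Y^2=X^3+u_4X+u_6$ of the cusp, and $U'\times\{0\}$ parametrizes
the cuspidal curves. All other fibres are stable. The discriminant in $U$ has
normalization $U'\times\{\zeta\}$, where $(u_4,u_6)=(-3\zeta^2,2\zeta^3)$.

There is a second description of this normalization. Choose a relative
coordinate $z$ on $\mathcal C$ centred at $y_0$, and identify the two points
$(z-w)^2=\sigma$. With $X=(z-w)^2-\sigma$ and $Y=(z-w)X$, the resulting
family has local equation $Y^2=X^2(X+\sigma)$. It defines a map
$$
\nu:B\times\{(w,\sigma)\}\longrightarrow U .
$$
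Normalizing a singular fibre recovers the point of $B$ and the pair of
points. So $\nu$ is a bijection onto the discriminant, and it identifies
$B\times\{(w,\sigma)\}$ with $U'\times\{\zeta\}$ and $\{\sigma=0\}$ with
$U'$.

\begin{Lemma}\label{cusp}
At the origin, the kernel of $d\nu$ is spanned by $\partial_\zeta$, and the
projection of $\partial_\zeta$ to $B$ is a nonzero multiple of $S(y_0)$.
\end{Lemma}

\begin{proof}
The first assertion is clear from the formula for $(u_4,u_6)$. Consider the
first order deformation in the direction $\partial_\sigma$, so that $w=0$
and $\sigma^2=0$. Put $\tilde z=z-\sigma/(3z)$. Then
$$
\tilde z^{\,2}=X+\sigma/3,\qquad \tilde z^{\,3}=Y .
$$
Thus this deformation is obtained by regluing a disc in $C$ through
$z\mapsto\tilde z$ and then making a cusp at $\tilde z=0$. The regluing has
cocycle $\pm\frac13z^{-1}\partial_z$. Hence $d\nu(\partial_\sigma)=d\nu(v)$
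for a vector $v$ tangent to $\{\sigma=0\}$ whose projection to $B$ is a
nonzero multiple of $S(y_0)$. The kernel is spanned by $\partial_\sigma-v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Replacing $N$ by a multiple, we may assume $N\ge3$. We use induction on $g$,
the case $g=1$ being empty. Let $\alpha$ be a holomorphic $p$-form with
$0<p<g$. By Lemma~\ref{higgs} it has vertical degree $0$, so we may assume
$n=0$. If $g=2$, the space $\Mb_2[N]$ is birational to the Siegel threefold
of level $N$. This has no nonzero holomorphic $1$-forms, since subgroups of
finite index of $\Sp_4(\Z)$ have finite abelianization. So let $g\ge3$ and
put $h=g-1$.

\emph{Step 1: over $\Delta_0$, the form $\alpha$ depends only on the
normalization of the curve.} Let $\gamma$ be the vanishing cycle of the
node. The points of $\Mb_g[N]$ over an irreducible curve with one node
correspond to level structures modulo the transvection $T_\gamma$. Move the
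two branches $y,y'$ of the node along loops $c,c'$ in the normalization $C$.
The monodromy lies in the unipotent radical of the stabilizer of $\gamma$ in
$\Sp_{2g}(\Z/N)$. The quotient of this radical by $\langle T_\gamma\rangle$
is $H$, and the image of the monodromy in it is $\pm(c-c')$, as one sees
from the action on a cycle crossing $\gamma$ once.

Over $B$, therefore, each component of the induced covering of $\mathcal C^2$
is the quotient of $\tC^2$ by the diagonal action of $H$. As $p\le h$,
Lemma~\ref{higgs} shows that the restriction of $\alpha$ to such a component
is the pull-back of a $p$-form $\beta$ on $B$.

\emph{Step 2: each of these forms $\beta$ is zero.} Fix a point $[C]$ of $B$
and a point $y_0\in C$, and consider $U=U'\times D$ as above. Let $Z$ be the
total space of the dual of the Hodge bundle on the complete modular curve
$X(N)$. Functions on $Z$ which are homogeneous of degree $k$ along the
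fibres are modular forms of weight $k$ and level $N$. The Weierstrass
coefficients give a map $(u_4,u_6):Z\to\C^2$; let $Z_D$ be the preimage
of $D$.

The monodromy over $U$ acts only on the homology of the Milnor fibre of the
cusp, which has genus one. So, away from the discriminant, each component of
the level $N$ covering of $U$ is a copy of $U'\times Z_D$. It gives a
meromorphic map $U'\times Z_D\dashrightarrow\Mb_g[N]$, and $\alpha$ pulls
back to a holomorphic form on $U'\times Z_D$.

Let $F_i$ be the fibres of $Z_D$ over the cusps of $X(N)$. Then
$U'\times F_i$ maps onto the discriminant by $\zeta=\kappa t^2$. Here $t$ is
the coordinate on $F_i$ given by the Tate curve, and $\kappa\ne0$ does not
depend on $i$. By Step 1, the restriction of $\alpha$ to $U'\times F_i$ is
pulled back from a form $\beta_i$ on $B$. We choose the component of the
covering so that $\beta$ is one of the $\beta_i$.

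The restriction of $\alpha$ to $U'\times\{x\}$ is independent of the point
$x$ of the zero section $X(N)$, because $X(N)$ is compact. Since $U'\to B$
is a submersion, all the $\beta_i$ equal $\beta$.

Let $v_2,\dots,v_p$ be tangent vectors to $U'$ at the origin, and let
$t\partial_t$ be the Euler field of $Z$. Consider the holomorphic function
$$
f=\alpha(t\partial_t,v_2,\dots,v_p)
$$
on $\{0\}\times Z_D$. Its part of degree $2$ along the fibres is a modular
form $f_2$ of weight $2$. On $F_i$ we have
$t\partial_t=2\zeta\partial_\zeta$, so
$$
f|_{F_i}=2\kappa\,\beta(\partial_\zeta,v_2,\dots,v_p)\,t^2+O(t^4),
$$
with $\beta$ evaluated at the origin. Thus $f_2$ has the same constant term
at every cusp. These constant terms are, up to a common factor, the residues
of $f_2(\tau)\,d\tau$ on $X(N)$. By the residue theorem they vanish.

Lemma~\ref{cusp} now shows that the contraction of $\beta$ with $S(y_0)$ is
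zero. The point $y_0$ is arbitrary and $p>0$, so $\beta=0$.

\emph{Step 3: the other boundary divisors.} These are dominated by products
$\Mb_{a,1}[N]\times\Mb_{b,1}[N]$ with $a+b=g$. By induction, a K\"unneth
component of positive degree in both factors has degree at least $g$. So
$\alpha$ restricts to a sum of two forms, one from each factor. Each of them
is recovered by fixing a point of the other factor. We may choose this point
over $\Delta_0$, so both vanish by Step 2.

\emph{Step 4: conclusion.} The mapping class group has virtual cohomological
dimension $4g-5$ \cite{Harer}. Hence $H^p_c(\M_g[N],\C)=0$ for $p\le2g-2$,
and $H^p(\Mb_g[N],\C)$ injects into the cohomology of the boundary. By
purity it injects into the cohomology of a resolution of the boundary, as in
\cite[Lemma 2.6]{AC}. Steps 2 and 3 give $\alpha=0$.
\end{proof}

\begin{Corollary}
For all $n$ and $0<p<g$, we have $h^{p,0}(\overline S_{g,n})=0$.
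\end{Corollary}

Indeed, a theta-characteristic is a quadratic form on $H_1(C,\Z/2)$, so
$\Mb_{g,n}[2]$ dominates each component of $\overline S_{g,n}$. The same
argument applies to moduli of Prym curves. By the congruence subgroup
property, for $g\ge2$ it applies to every finite covering defined by a
subgroup of $\Sp_{2g}(\Z)$.

\section{Theta Series and Forms of Degree $g$}\label{theta}

Holomorphic $g$-forms on Siegel modular varieties arise from theta series of
binary quadratic forms: see \cite{And}, \cite{Wei}. We recall the
construction in one case, and check that it gives a nonzero form on the
moduli space of curves.

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
It suffices to treat $n=0$ and $N=8$. Equip $\C$ with the bilinear form
$\mathrm{Re}(x\bar x')$. The lattice $\Lambda=2\Z[i]$ is even, with dual
$\Lambda^*=\frac12\Z[i]$. For $\mu\in(\Lambda^*/\Lambda)^g$, define a
$g$-form on the Siegel upper half space by
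$$
\Theta_\mu=\sum_{x\in\mu+\Lambda^g}\exp(\pi i\,\bar x^t\tau x)\;
(d\tau\,x)_1\wedge\dots\wedge(d\tau\,x)_g .
$$
An integral translation of $\tau$ multiplies $\Theta_\mu$ by a root of
unity, which is $1$ for the translation of $\tau_{11}$ by $8$.

Under $\tau\mapsto-\tau^{-1}$, the wedge product becomes
$\det(\tau)^{-1}\bigwedge_a(d\tau\,\tau^{-1}x)_a$. If $P$ is a holomorphic
polynomial on $\C^g$, the Fourier transform of
$P(\tau^{-1}x)\exp(-\pi i\,\bar x^t\tau^{-1}x)$ is
$$
(-i)^g\det(\tau)\,P(x)\exp(\pi i\,\bar x^t\tau x).
$$
To see this, complete the square, and note that nonconstant holomorphic
monomials have Gaussian average zero. By Poisson summation, the span of the
$\Theta_\mu$ is stable under $\Sp_{2g}(\Z)$. For $g\ge2$, the principal
congruence subgroup of level $8$ is normally generated by the eighth power
of a transvection \cite{Men}. So it fixes each $\Theta_\mu$.

Pull $\Theta_\mu$ back by the period map. The result is holomorphic on
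curves of compact type. Near a general point of $\Delta_0=\{q=0\}$, we may
assume that $\tau_{11}-\frac1{2\pi i}\log q$ and all the other entries of
$\tau$ are holomorphic. The differential $d\tau_{11}$ occurs only in terms
with $x_1\ne0$, and these carry a positive power of $q^{1/8}$. The pull-back
is therefore regular in codimension one. As the singularities are finite
quotients, it is a holomorphic form on $\Mb_g[8]$.

Take $\mu=(\frac12,\dots,\frac12)$ and restrict to chains of $g$ elliptic
curves, where $\tau$ is diagonal. We get $\bigwedge_af(\tau_{aa})d\tau_{aa}$,
with
$$
f(\tau)=\sum_{x\in\frac12+\Lambda}x\,e^{\pi i|x|^2\tau}
=\tfrac12e^{\pi i\tau/4}+\cdots\ne0 .
$$
Hence the form is nonzero.
\end{proof}

\begin{remark}\label{prym}
{\rm Theorem~\ref{main}(i) does not extend unchanged to all finite
unramified coverings of $\M_g$. For $g\ge3$, pull back the above form of
degree $g-1$ by the Prym map. The closure of the Prym locus contains all
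Jacobians of dimension $g-1$, so we get a nonzero $(g-1)$-form on a finite
covering of $\M_g$.}
\end{remark}

\section{Holomorphic Forms on Moduli Spaces of Stable Curves}\label{one}

In genus two, Canning, Larson, Payne and Willwacher
\cite[Section 3]{CLPW} deduce from Petersen's work \cite{Pet} that a
holomorphic form of degree $p>0$ is a sum of forms depending on $p-3$ marked
points. They also show that
\begin{equation}\label{genustwo}
h^{p,0}(\Mb_{2,n})=0\quad\text{for all $n$ and all even $p>0$.}
\end{equation}
We use (\ref{genustwo}) to prove a statement of the first kind in every
genus.

\begin{Theorem}\label{levelone}
Let $g\ge2$ and $p>0$. Every holomorphic $p$-form on $\Mb_{g,n}$ is a sum of
pull-backs of forms on spaces $\Mb_{g,m}$ with $m\le p-2g+2$, under
forgetful maps. In particular, $h^{p,0}(\Mb_{g,n})=0$ for $0<p<2g-2$.
\end{Theorem}

In this section we work with the moduli stacks. The Hodge bundle is denoted
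by $\E$, and $\Mb_1$ stands for $\Mb_{1,1}$. The gluing maps are
$$
\xi_0:\Mb_{g-1,2}\to\Mb_g,\qquad
\xi_a:\Mb_{a,1}\times\Mb_{g-a,1}\to\Mb_g\quad(0<a<g).
$$

Let $\alpha$ be a holomorphic $(j+m)$-form on $\Mb_{g,n+m}$. It is regular
on the locus of $m$-tuples of smooth points in the $m$-th fibre power of the
universal curve over $\Mb_{g,n}$. This fibre power is normal, and the
complement of that locus has codimension two. So contraction with the $m$
vertical directions gives a section
$$
s\in H^0(\Mb_{g,n},\Omega^j\otimes\E^{\otimes m}).
$$
We call $s$ the \emph{symbol} of $\alpha$, and $j$ its \emph{degree}. Let
$\Sigma^j_{g,n}(m)$ be the space of these symbols, and $\Sigma^j_{g,n}$ the
direct sum over $m$. We write $\Sigma_g^j$ for symbols on $\Mb_g$. The
following properties will be used.

\smallskip
(S1) The pull-back of a symbol under $\xi_0$ is a symbol. Its pull-back
under $\xi_a$ is a sum of products of symbols, with the $m$ tensor factors
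distributed between the two sides. This follows by restricting $\alpha$ to
the boundary divisors lying over these maps and applying the K\"unneth
formula. By the \emph{factors} of such a sum we mean those in a shortest
expression for one of its homogeneous components.

\smallskip
(S2) Let $g\ge2$, and let $s\in\Sigma^j_{g,n}(m)$ have vertical degree $r$
over $\Mb_g$. Then its leading parts lie in $\Sigma_g^{j-r}(m+r)$, and if
$r=0$ then $s$ is pulled back from $\Mb_g$. Indeed, for the leading part
indexed by $A$, fix the marked points outside $A$ along a multisection over
$\M_g$, and take the trace of $\alpha$ to $\Mb_{g,m+r}$. This is a
holomorphic form whose symbol is a positive multiple of the leading part.

\smallskip
(S3) If $g\ge2$ and $m\ge1$, then $\Sigma_g^j(m)=0$ for $j<g$, by
Lemma~\ref{higgs}. The same argument applies to $g=1$ and $j=0$. Thus
$\Sigma_g^0$ consists of the constants. Also $\Sigma^1_2=0$, since $\Mb_2$
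is rational. Finally $\Sigma^2_2=0$: the hyperelliptic involution forces $m$
to be even, and then (\ref{genustwo}) applies.

\smallskip
Let $s,s'\in\Sigma_g^j(m)$ be the symbols of $\alpha,\alpha'$. Let
$T(s,s')\in H^{2j}(\Mb_g,\C)$ be the push-forward of
$[\alpha\wedge\overline{\alpha'}]$, normalized by a constant. The forgetful
map is flat, and its fibres are reduced unions of varieties birational to
products of components of the curve. So Fubini's theorem gives
\begin{equation}\label{fubini}
\int_Yf^*T(s,s')\cup[\varphi]=\int_Yi^{j^2}\langle f^*s,f^*s'\rangle
\wedge\varphi
\end{equation}
for any morphism $f:Y\to\Mb_g$ with $Y$ smooth and proper, and any closed
form $\varphi$ on $Y$. The bracket combines the wedge product with the $L^2$
product of holomorphic $1$-forms on the normalized curves. In particular,
$f^*s=0$ implies $f^*T(s,s')=0$. We use the same letter $T$ for pull-backs
to $\Mb_{g,n}$.

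For $\mathbf a=(a_1,\dots,a_n)$ with $\sum a_i=0$, put
$$
\theta(\mathbf a)=\frac12\sum_ia_i^2\psi_i-\frac12\sum_Da_D^2[D],
\qquad \DR_g(\mathbf a)=\frac{\theta(\mathbf a)^g}{g!}.
$$
Here $D$ runs over the separating boundary divisors of $\Mb_{g,n}$, and
$a_D$ is the total weight on one side. On curves of compact type,
$\theta(\mathbf a)$ is the pull-back of the normalized theta divisor under
the Abel--Jacobi map, and $\theta(\mathbf a)^{g+1}=0$ there: see
\cite{Hain2}, \cite{GZ}. Hence
\begin{equation}\label{hain}
T\cdot\theta(\mathbf a)^{g+1}=0\qquad\text{whenever }\xi_0^*T=0 .
\end{equation}
The class $\theta$ is compatible with forgetting points of weight zero. On a
separating divisor it restricts to the sum of the classes $\theta$ of the
two sides, with the balancing weights at the node.

A symbol on $\Mb_g$ is \emph{cuspidal} if its pull-back to every boundary
divisor is zero. Let $\K_g$ be the space of cuspidal symbols of degree
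$2g-1$.

\begin{Lemma}\label{cuspidal}
A nonzero cuspidal symbol on $\Mb_g$ has degree at least $2g-1$. For each
$m$, the Hermitian form
$$
w(s,s')=\int_{\Mb_{g,2}}T(s,s')\,\DR_g(1,-1)
$$
is positive definite on $\K_g\cap\Sigma_g^{2g-1}(m)$.
\end{Lemma}

\begin{proof}
Let $s\ne0$ be cuspidal of degree $j$. Put $T=T(s,s)$ and $e=3g-1-j$. On
$\Mb_{g,2}$ we have $T\,\theta(1,-1)=T\psi$, where
$\psi=(\psi_1+\psi_2)/2$. The class $\psi$ is nef and big, so $\psi=A+E$
with $A$ ample and $E$ effective. Formula (\ref{fubini}), applied to
resolutions of the components of $E$, gives $\int TEA^k\psi^{e-1-k}\ge0$ for
all $k$. Hence
$$
\int T\,\theta(1,-1)^e=\int T\psi^e\ge\int TA^e>0 .
$$
By (\ref{hain}) we get $e\le g$. The case $e=g$ is the second assertion.
\end{proof}

The next result finds an elliptic tail for certain symbols just below this
bound. Relation (\ref{comm}) in its proof is the one which gives the
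commutativity of Buryak's double ramification hierarchy \cite{Bur}; see also
\cite{BSSZ}.

\begin{Proposition}\label{tail}
Let $G\ge2$ and $0\ne s\in\Sigma_G^{2G-2}(m)$. Assume that $\xi_0^*s=0$ and
that, for $0<h<G$, all factors of $\xi_h^*s$ are pulled back from $\K_h$ and
$\K_{G-h}$ respectively. Then $\xi_1^*s\ne0$.
\end{Proposition}

\begin{proof}
Add two marked points $x,y$ with weights $\varepsilon,-\varepsilon$, and
differentiate (\ref{hain}) at $\varepsilon=0$. Multiplying by
$\psi_x\psi_y^2$, we get
\begin{equation}\label{comm}
\sum_Da_D\int_DT\cdot\DR_g(\mathbf a,0,0)\,\psi_x\psi_y^2=0 .
\end{equation}
Here $D$ runs over the divisors separating $x$ from $y$, and $a_D$ is the
weight on the side of $x$. Write $p_k=\sum a_i^k$.

\emph{Step 1.} Let $s',s''\in\K_h$, and put $T=T(s',s'')$ and $w=w(s',s'')$.
We claim that
\begin{equation}\label{F}
F(a_1,a_2,a_3):=\int_{\Mb_{h,4}}T\cdot\DR_h(a_1,a_2,a_3,0)\,\psi_4^2
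=h\,w\,p_{2h}.
\end{equation}
Apply (\ref{comm}) in genus $h$ with four weights. By cuspidality, one side
of each contributing divisor has genus $0$. For dimension reasons, this side
carries $x$ and two weights, or $y$ and three weights. With the dilaton
equation we obtain
$$
\sum_{i<j}(a_i+a_j)\,F(a_i+a_j,a_k,a_l)+2h\,w\,p_{2h+1}=0,
$$
where $\{i,j,k,l\}=\{1,2,3,4\}$. The polynomial $hw\,p_{2h}$ satisfies this
equation. So $F_0=F-hw\,p_{2h}$ satisfies it with $w=0$.

The polynomial $F_0$ is symmetric and homogeneous of degree $2h$ on the
plane $a_1+a_2+a_3=0$. Setting $a_4=0$ gives $F_0(1,-1,0)=0$. As its degree
is even, $F_0$ is then divisible by $(a_1a_2a_3)^2$. Now put
$a_4=\varepsilon$ and $a_i=b_i-\varepsilon/3$ for $i\le3$, with
$\sum b_i=0$. The terms with $j\le3$ are $O(\varepsilon^2)$. By Euler's
identity, the others add up to
$(2h+2)F_0(b_1,b_2,b_3)\,\varepsilon+O(\varepsilon^2)$. Hence $F_0=0$.

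\emph{Step 2.} Let $w_h$ be the squared norm of $\xi_h^*s$ for $w\otimes w$,
different distributions of the tensor factors being orthogonal. Put
$t_h=h(G-h)w_h$. By Lemma~\ref{cuspidal}, we have $t_h=t_{G-h}\ge0$, and not
all $t_h$ vanish. We must show that $t_1>0$.

Apply (\ref{comm}) to $T=T(s,s)$ with three weights. Divisors with a side of
genus $0$ contribute a multiple of $p_{2G+1}$, because that side must carry
$x$ and two weights. On the other divisors, (\ref{fubini}) expresses $T$ as
a sum of products of classes as in Step 1. For dimension reasons, the side
of $x$ then carries exactly one weight. The dilaton equation and (\ref{F})
show that
$$
\sum_{h=1}^{G-1}t_h\,p_{2h+1}\,p_{2G-2h}
$$
is a constant multiple of $p_{2G+1}$ on the plane $a_1+a_2+a_3=0$.

Put $P(u,v)=\sum t_hu^{2h-1}v^{2G-2h-1}$, and subtract
$(\sum t_h)p_{2G+1}$. Since $P$ is symmetric, we find a constant $c$ with
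\begin{equation}\label{three}
P(a_1,a_2)+P(a_1,a_3)+P(a_2,a_3)=c\,\frac{p_{2G+1}}{a_1a_2a_3}.
\end{equation}
This is the classical three-term relation of odd period polynomials.

\emph{Step 3.} Substitute $(1+\varepsilon,1-\varepsilon,-2)$ in
(\ref{three}). Write $k=2h-1$ and $l=2G-2h-1$. Modulo $\varepsilon^3$, the
left side is $-\sum t_h(A_h+B_h\varepsilon^2)$, where
$$
A_h=2^{l+1}-1,\qquad B_h=(2^{l+1}-1)\binom k2-\binom l2+kl .
$$
The right side is a multiple of $1+\rho\,\varepsilon^2$, with
$$
\rho=1-\binom{2G+1}2\Big/(4^G-1)<1 .
$$
Therefore $\sum t_hB_h=\rho\sum t_hA_h<\sum t_hA_h$. For $h\ge2$ we have
$k\ge3$, so
$$
B_h-A_h\ge2(2^{l+1}-1)-\binom l2+kl>0 .
$$
It follows that $t_1>0$.
\end{proof}

\begin{Proposition}\label{symbols}
If $g\ge2$ and $0<j<2g-2$, then $\Sigma_g^j=0$.
\end{Proposition}

\begin{proof}
We use induction on $g$; the case $g=2$ is in (S3). Let $g\ge3$, and suppose
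that $0\ne s\in\Sigma^j_g(m)$ with $0<j\le2g-3$.

\emph{Step 1: $\xi_0^*s=0$.} By (S2), (S3) and induction, $\xi_0^*s$ cannot
have vertical degree $2$. Its contractions with the two vertical directions
are, by symmetry, given by a single $X\in\Sigma_{g-1}^{j-1}(m+1)$. We write
$X(y)$ for the value of the new tensor factor at $y$.

Use the notation of Lemma~\ref{cusp}, with $h=g-1$. The cuspidal curves have
codimension two in $U$, and $\E$ extends to a vector bundle on $U$. So $s$
extends to $U$ by Hartogs' theorem, and $\nu^*s$ is annihilated by
$\partial_\zeta$ at the origin. Write
$$
\nu^*s=\beta_0+dw\wedge\beta_1+d\sigma\wedge\beta_2 ,
$$
where the $\beta_i$ involve only differentials from $B$. At the origin,
$\beta_1=2X(y_0)$. Contract with $\partial_\zeta$ and take the coefficient
of $dw$. By Lemma~\ref{cusp}, the contraction of $X(y_0)$ with $S(y_0)$ is
zero, for every $y_0$.

If $j-1\ge g-1$, then $X=0$ by Lemma~\ref{koszul}(b). Otherwise $X=0$ by
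(S3). So $\xi_0^*s$ is pulled back from $\Mb_{g-1}$. By Lemma~\ref{cusp}
again, it is annihilated by all Schiffer variations, hence zero.

\emph{Step 2: degrees on separating divisors.} Let $a+b=g$. By Step 1, all
factors of $\xi_a^*s$ pull back to zero on $\Delta_0$, so none is constant.
By (S2), (S3) and induction, a factor of genus $a$ has degree at least
$2a-2$. If equality holds, then $a\ge2$ and the factor is pulled back from
$\Mb_a$. Since $j\le2g-3$, we conclude:

\smallskip
$(*)$ In a component of $\xi_a^*s$, the first factors have degree at most
$2a-1$. If equality holds, the second factors are pulled back from
$\Sigma_b^{2b-2}$.

\smallskip
By Lemma~\ref{cuspidal}, $s$ is not cuspidal. Let $h\ge1$ be minimal with
$\xi_h^*s\ne0$. The first factors of $\xi_h^*s$ pull back to zero on all
divisors $\Mb_{a,1}\times\Mb_{h-a,2}$ with $0<a<h$. So, if $h\ge2$, their
leading parts are cuspidal. In all cases they have degree at least $2h-1$.
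By $(*)$, any second factor is the pull-back of a nonzero
$R\in\Sigma_G^{2G-2}$, where $G=g-h\ge2$ and $\xi_0^*R=0$.

\emph{Step 3: $R$ satisfies the hypotheses of Proposition~\ref{tail}.} The
second factors of $\xi_h^*s$ do not depend on the point of attachment. So if
$R$ is nonzero on a boundary divisor, we may attach the curve of genus $h$
to either of its sides, and $s$ is nonzero on the resulting stratum.

Let $a+b=G$, and consider a nonzero component of $\xi_a^*R$ of bidegree
$(j_1,j_2)$. Attaching the curve of genus $h$ to the side of genus $b$, we
see that $\xi_a^*s$ has a first factor of degree $j_1$. By $(*)$,
$j_1\le2a-1$. Symmetrically $j_2\le2b-1$, and both are equalities because
$j_1+j_2=2G-2$. The second part of $(*)$ now shows that, for $b\ge2$, the
second factors of $\xi_a^*R$ have vertical degree $0$. Thus they are pulled
back from $\Sigma_b^{2b-1}$, and likewise the first factors from
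$\Sigma_a^{2a-1}$.

Let $Y\in\Sigma_b^{2b-1}$ be such a second factor. It vanishes on
$\Delta_0$. Suppose that $\xi_c^*Y$ has a nonzero component of bidegree
$(k_1,k_2)$, where $c+c'=b$. Attaching the curve of genus $a$ to the side of
genus $c'$, we see that $\xi_c^*R$ has a first factor of degree $k_1$. Hence
$k_1=2c-1$, and similarly $k_2=2c'-1$. This contradicts $k_1+k_2=2b-1$. So
$Y\in\K_b$, and by symmetry the first factors lie in $\K_a$.

\emph{Step 4: conclusion.} Proposition~\ref{tail} gives $\xi_1^*R\ne0$.
Attaching the curve of genus $h$ to the side of genus $G-1$, we get
$\xi_1^*s\ne0$. Hence $h=1$. Attaching it instead to the elliptic side, we
see that $\xi_2^*s$ has a first factor of degree $1+1=2$. By Step 2, this
factor is pulled back from $\Sigma_2^2$, which is zero by (S3). This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{levelone}]
Let $\alpha\ne0$ have degree $p>0$ and vertical degree $r$ over $\Mb_g$. Its
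leading parts lie in $\Sigma_g^{p-r}(r)$. By (S3) and
Proposition~\ref{symbols}, $r\le p-2g+2$. Subtract from $\alpha$ the
pull-backs of forms on $\Mb_{g,r}$ having these symbols. The difference is
zero or has smaller vertical degree, and we conclude by induction on $r$.
\end{proof}

\begin{Corollary}
Let $g\ge2$. Then $H^j(\Mb_g,(\E^\vee)^{\otimes m})=0$ for all $m\ge0$ and
all $j<2g-2$, unless $j=m=0$.
\end{Corollary}

\begin{proof}
The last proof gives
$h^{p,0}(\Mb_{g,n})=\sum_m\binom nm\dim\Sigma_g^{p-m}(m)$. The derived
direct image of $\mathcal O$ under each one-point forgetful map is
$\mathcal O\oplus\E^\vee[-1]$. Hence
$$
h^{0,p}(\Mb_{g,n})=\sum_m\binom nm h^{p-m}(\Mb_g,(\E^\vee)^{\otimes m}).
$$
The two sums agree for all $n$, so they agree term by term.
\end{proof}

Three problems are left open. For the second one, note that the canonical
forms of $\Mb_g$ have degree $3g-3$. In the third, the bound would be
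optimal by Remark~\ref{prym}, and the case $p=1$ is a form of Ivanov's
question on the virtual first Betti number of mapping class groups.

\begin{Question}
{\rm Is every holomorphic $g$-form on $\Mb_g[N]$ pulled back from the moduli
space of abelian varieties? What is the least positive degree of a
holomorphic form on $\overline S_{g,n}$?}
\end{Question}

\begin{Question}
{\rm Is $h^{p,0}(\Mb_{g,n})=0$ for all $0<p<3g-3$?}
\end{Question}

\begin{Question}
{\rm Do the smooth projective models of all finite unramified coverings of
$\M_g$ satisfy $h^{p,0}=0$ for $0<p<g-1$?}
\end{Question}

\begin{thebibliography}{99}

\bibitem{And} G. W. Anderson, \emph{Theta functions and holomorphic
differential forms on compact quotients of bounded symmetric domains},
Duke Math. J. 50 (1983).

\bibitem{AC} E. Arbarello, M. Cornalba, \emph{Calculating cohomology groups
of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES 88
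(1998).

\bibitem{BF} G. Bini, C. Fontanari, \emph{Moduli of curves and spin
structures via algebraic geometry}, Trans. Amer. Math. Soc. 358 (2006);
arXiv:math/0410201.

\bibitem{Bur} A. Buryak, \emph{Double ramification cycles and integrable
hierarchies}, Comm. Math. Phys. 336 (2015); arXiv:1403.1719.

\bibitem{BSSZ} A. Buryak, S. Shadrin, L. Spitz, D. Zvonkine, \emph{Integrals
of $\psi$-classes over double ramification cycles}, Amer. J. Math. 137
(2015).

\bibitem{CLP} S. Canning, H. Larson, S. Payne, \emph{Extensions of
tautological rings and motivic structures in the cohomology of
$\Mb_{g,n}$}, arXiv:2307.08830.

\bibitem{CLPW} S. Canning, H. Larson, S. Payne, T. Willwacher,
\emph{FA-modules of holomorphic forms on $\Mb_{g,n}$}, arXiv:2509.08774.

\bibitem{FNPT} F. F. Favale, J. C. Naranjo, G. P. Pirola, S. Torelli,
\emph{Holomorphic $1$-forms on some coverings of the moduli space of
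curves}, arXiv:2210.07125.

\bibitem{Fon} C. Fontanari, \emph{Holomorphic differential forms on moduli
spaces of stable curves}, arXiv:2306.06978.

\bibitem{Green} M. Green, \emph{Koszul cohomology and the geometry of
projective varieties}, J. Differential Geom. 19 (1984).

\bibitem{GZ} S. Grushevsky, D. Zakharov, \emph{The zero section of the
universal semiabelian variety and the double ramification cycle}, Duke Math.
J. 163 (2014); arXiv:1206.3534.

\bibitem{Hain1} R. Hain, \emph{Torelli groups and geometry of moduli spaces
of curves}, in: Current Topics in Complex Algebraic Geometry, MSRI Publ. 28
(1995).

\bibitem{Hain2} R. Hain, \emph{Normal functions and the geometry of moduli
spaces of curves}, in: Handbook of Moduli I, International Press (2013).

\bibitem{Harer} J. Harer, \emph{The virtual cohomological dimension of the
mapping class group of an orientable surface}, Invent. Math. 84 (1986).

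\bibitem{LL} A. Landesman, D. Litt, \emph{Canonical representations of
surface groups}, Ann. of Math. 199 (2024).

\bibitem{Men} J. Mennicke, \emph{Zur Theorie der Siegelschen Modulgruppe},
Math. Ann. 159 (1965).

\bibitem{Pet} D. Petersen, \emph{Cohomology of local systems on the moduli
of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).

\bibitem{Put1} A. Putman, \emph{The second rational homology group of the
moduli space of curves with level structures}, Adv. Math. 229 (2012).

\bibitem{Put2} A. Putman, \emph{The stable cohomology of the moduli space of
curves with level structures}, preprint (2022).

\bibitem{RW} O. Randal-Williams, \emph{Homology of the moduli spaces and
mapping class groups of framed, $r$-Spin and Pin surfaces}, J. Topol. 7
(2014).

\bibitem{Wei} R. Weissauer, \emph{Vektorwertige Siegelsche Modulformen
kleinen Gewichtes}, J. Reine Angew. Math. 343 (1983).

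\end{thebibliography}

\end{document}
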